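\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\bG{\mathbf G}
\def\cH{\mathcal H}
\def\cA{\mathcal A}
\def\ra{\rightarrow}

\begin{document}
\title{The span of flat cycles in the homology of $\Gamma\backslash\SL_m\R/\SO(m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every finite index subgroup $\Gamma$ of $\SL_m\Z$, the flat $(m-1)$-tori span the kernel of $H_{m-1}(\Gamma;\Q)\ra H_{m-1}(\SL_m\Q;\Q)$. At level $N$ this span has dimension at least a constant times $N^{2m}$. The exponent is sharp for $m\geq4$, and we find the leading term for $m\geq5$. The description of the span extends to simple arithmetic groups whose rational and real ranks agree.
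\end{abstract}
\maketitle

\section{Introduction}
A locally symmetric space of finite volume and real rank $r$ contains many immersed flat $r$-tori \cite{PrR}. Each of them carries a homology class, and one would like to know how much of the homology in degree $r$ arises in this way. We answer this question for the quotients of $H:=\SL_m\R/\SO(m)$, $m\geq3$, by finite index subgroups $\Gamma<\SL_m\Z$.

Here the tori come from totally real fields. If $\tau\in\SL_m\Q$ has real eigenvalues and irreducible characteristic polynomial, then its centralizer in $\Gamma$ acts cocompactly on a maximal flat of $H$. The class of the quotient torus in $H_{m-1}(\Gamma\backslash H;\Q)=H_{m-1}(\Gamma;\Q)$ is a \emph{flat cycle}. Write $F(\Gamma)$ for the span of the flat cycles, and $\Gamma(N)$ for the kernel of $\SL_m\Z\ra\SL_m(\Z/N)$. Avramidi and Nguyen-Phan \cite{ANP} proved that $\dim F(\Gamma\cap\Gamma(p^n))$ tends to infinity with $n$.

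There is one evident constraint on $F(\Gamma)$: invariant differential forms on $H$ vanish on flat cycles. Our main result says that it is the only one.

\begin{thm}\label{span}
For $m\geq3$ and every finite index subgroup $\Gamma<\SL_m\Z$, the sequence
$$0\ra F(\Gamma)\ra H_{m-1}(\Gamma;\Q)\ra H_{m-1}(\SL_m\Q;\Q)\ra0$$
is exact. Thus the codimension of $F(\Gamma)$ is the number $c_m$ of ways to write $m-1$ as a sum of distinct terms of the sequence $5,9,13,\dots$.
\end{thm}

For instance, flat tori span all of $H_{m-1}(\Gamma;\Q)$ when $m=3,4,5,7,8,9$. The proof has three parts.
\begin{itemize}
\item[1)] From a cohomology class that is not invariant under $\SL_m\Q$ we produce, by taking combinations of translates, an eigenvector for a very special character $\psi$ of some $\Gamma(N)$.
\item[2)] We show that $H_{m-1}(\Gamma(N);\C_\psi)$ is spanned by classes $\langle B\rangle$ attached to bases $B$ of $\Q^m$.
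\item[3)] For each $B$ we write down a flat torus made of $m!$ simplices. Its twisted class is $\langle B\rangle$ times a nonzero Vandermonde determinant.
\end{itemize}

Theorem \ref{span} turns the growth of $F(\Gamma)$ into a question about a Betti number, which can be attacked with automorphic forms. Put
$$\beta_m(N):=\Big(\frac{m-1}{24}-\frac1{4N}\Big)N^{2m}\prod_{p\mid N}(1-p^{-m})(1-p^{1-m}).$$

\begin{thm}\label{growth}
For all $m\geq3$ and $N\geq3$ we have $\dim F(\Gamma(N))\geq\beta_m(N)$. If $m\geq5$, then
$$\beta_m(N)\leq\dim F(\Gamma(N))\leq\beta_m(N)+2N^m.$$
If $m=4$, then $\dim F(\Gamma(N))=O_\epsilon(N^{8+\epsilon})$ for every $\epsilon>0$.
\end{thm}

\begin{rem}
If $\Gamma'<\Gamma$ has finite index, then $F(\Gamma')$ maps onto $F(\Gamma)$. So for every $\Gamma$ and every prime $p$, the dimension of $F(\Gamma\cap\Gamma(p^n))$ is at least a constant times $p^{2mn}$ for large $n$. For $m\geq5$ it has exactly this order. For $m=3$ we do not prove a matching upper bound.
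\end{rem}

It is also asked in \cite{ANP} whether flat cycles are \emph{peripheral}, that is, come from the homology of the Borel--Serre boundary. The answer depends on $m$.

\begin{cor}\label{peripheral}
If $m=3$, then $\Gamma(53)\backslash H$ contains a flat cycle that is not peripheral. If $m\geq5$ and $\Gamma$ is torsionfree, then every flat cycle is peripheral.
\end{cor}

Finally, the method is not confined to $\SL_m$.

\begin{thm}\label{general}
Let $\bG$ be a connected, simply connected, almost $\Q$-simple group whose $\Q$-rank and $\R$-rank are both equal to $r\geq2$. For every congruence subgroup $\Gamma$, the $r$-dimensional flat cycles span the kernel of the surjection $H_r(\Gamma;\Q)\ra H_r(\bG(\Q);\Q)$.
\end{thm}

This covers $\mathrm{Sp}_{2n}\Z$, the other Chevalley groups of rank at least two, and $\SL_m$ over imaginary quadratic integers. We treat $\SL_m\Z$ first because there everything is explicit.

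\subsection*{Related work}
The strongest earlier lower bound that we know is due to Studenmund and Tshishiku \cite{ST}. They show that $\dim F(\Gamma(p^n))$ is at least a constant times $p^{mn}$, for infinitely many primes $p$. Theorem \ref{growth} doubles this exponent and applies to all levels. Flat cycles for orthogonal groups and for products of hyperbolic planes are studied in \cite{Ts,Zs,ST}. All of these papers detect flats by intersecting them with complementary submanifolds. We do not use intersections.

In degrees below the rank, the cohomology of $\Gamma$ consists of invariant forms, by Li--Sun \cite{LS} and Bader--Sauer \cite{BaS}. Our argument reproves this along the way for the groups we consider. Classes in degree $m-1$ have been constructed from Eisenstein series in \cite{LeS,BCG,GG}, and Branchereau \cite{Br} relates them to modular forms of weight $m$ and evaluates them on flat tori. The count in Theorem \ref{growth} uses Franke's filtration \cite{Fr} in the way Li and Sun do, one degree higher.

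Several ingredients are borrowed. The classes $\langle B\rangle$ are a twisted form of modular symbols \cite{AR}, close to the partial modular symbols of \cite{DD,Xu}. The fields we use, with their explicit units, go back to \cite{ABC}, and similar ones appear in \cite{Sh,ST}. Cutting a unit torus into simplices indexed by permutations is familiar from Shintani domains \cite{Co}. The action of the affine Weyl group in Section \ref{other} is modelled on the B\"acklund transformations of Noumi and Yamada \cite{NY}.

\section{Invariant classes}\label{invariant}
In this section we reduce Theorems \ref{span} and \ref{general} to the statement that a certain action is trivial. Let $\bG$ be as in Theorem \ref{general} and put $G=\bG(\Q)$. For Theorem \ref{span} take $\bG=\SL_m$ and $r=m-1$; in that case every finite index subgroup is a congruence subgroup \cite{BMS}.

Suppose a subgroup $A\cong\Z^r$ of $\Gamma$ acts cocompactly by translations on a maximal flat. The corresponding \emph{flat cycle} is the image in $H_r(\Gamma;\Q)$ of a generator $[A]$ of $H_r(A;\Z)$. Passing to a finite index subgroup of $A$ multiplies the class by the index.

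\subsection*{The limit over all levels}
Let $\cH^i$ be the direct limit of the groups $H^i(\Gamma;\C)$ over all congruence subgroups. The group $G$ acts on it by conjugation, and the transfer shows that $H^i(\Gamma;\C)=(\cH^i)^\Gamma$. Whether a class vanishes on all flat cycles does not depend on the level at which we view it. So these classes form a $G$-submodule $Z\subset\cH^r$.

\subsection*{Invariant forms}
Borel and Yang \cite{BY} proved that $H^*(G;\C)$ is the algebra of $\bG(\R)$-invariant forms on the symmetric space. An invariant $r$-form restricts to a constant multiple of the volume form on a maximal flat. A Weyl reflection reverses the orientation of the flat, so the constant is zero. Hence $H^r(G;\C)$ maps into $Z$.

For $\SL_m$, the invariant forms are an exterior algebra on generators of degrees $5,9,13,\dots$ (up to a bound larger than $m$), and one generator of degree $m$ when $m$ is even. So their dimension in degree $m-1$ is $c_m$.

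\begin{prp}\label{reduction}
Suppose that $G$ acts trivially on $Z$, and on $\cH^i$ for all $i<r$. Then for every congruence subgroup $\Gamma$ the map $H_r(\Gamma;\Q)\ra H_r(G;\Q)$ is onto, and the flat cycles span its kernel.
\end{prp}
\begin{proof}
The group $G$ acts on the restricted product, over all primes $p$, of the Bruhat--Tits buildings of the groups $\bG(\Q_p)$. This complex is contractible. By strong approximation, a restricted product of alcoves $D$ is a strict fundamental domain. The stabilizers $G_\sigma$ of its cells are congruence subgroups. Consider the spectral sequence
$$E_1^{a,b}=\prod_{\sigma\subset D,\ \dim\sigma=a}H^b(G_\sigma;\C)\ \Longrightarrow\ H^{a+b}(G;\C).$$
For $b<r$ the coefficient system is constant, equal to $\cH^b$. Since $D$ is contractible, $E_2^{a,b}=0$ for $a>0$ and $b<r$. So $H^r(G;\C)$ maps isomorphically onto $E_2^{0,r}$, the subspace of $\cH^r$ fixed by all vertex stabilizers. This subspace contains $Z$ by hypothesis, and we saw above that it is contained in $Z$.

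Thus $H^r(G;\C)$ injects into $H^r(\Gamma;\C)$, with image the annihilator of the flat cycles. Now dualize.
\end{proof}

\subsection*{Eigenvectors}
Let $\psi$ be a character of $\Gamma$ whose kernel is a congruence subgroup, and let $\C_\psi$ be the corresponding module. Then
$$H_i(\Gamma;\C_\psi)=(H_i(\ker\psi;\C)\otimes\C_\psi)_\Gamma.$$
We call $\psi$ \emph{good} if
\begin{itemize}
\item $H_i(\Gamma;\C_\psi)=0$ for $i<r$, and
\item $H_r(\Gamma;\C_\psi)$ is spanned by the images of flat cycles of $\ker\psi$.
\end{itemize}
A nonzero class $c\in\cH^i$ with $\gamma c=\psi(\gamma)c$ for all $\gamma\in\Gamma$ is a nonzero functional on $H_i(\Gamma;\C_\psi)$. If $\psi$ is good, it follows that $i\geq r$ and $c\notin Z$. So the hypothesis of Proposition \ref{reduction} follows from this statement:
\begin{itemize}
\item[($\star$)] Every $G$-submodule of $\cH^i$ on which $G$ acts nontrivially contains an eigenvector for a good character of some congruence subgroup.
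\end{itemize}

\section{Test characters}
In this section and the next two, $G=\SL_m\Q$. We number the standard basis of $\Z^m$ as $e_0,\dots,e_{m-1}$, with indices read modulo $m$, and put
$$v=e_0+\dots+e_{m-1},\qquad\eta(x)=x_0+\dots+x_{m-2}-(m-1)x_{m-1}.$$
Note that $\eta(v)=0$. Let $\zeta$ be a root of unity whose order $n$ divides $N$ and satisfies $n\geq m$. The formula
$$\psi(1+NX)=\zeta^{\eta(Xv)}$$
defines a character of $\Gamma(N)$, which we call a \emph{test character}.

\begin{lem}\label{test}
Every $G$-submodule of $\cH^i$ on which $G$ acts nontrivially contains an eigenvector for a test character.
\end{lem}
\begin{proof}
The group $G$ is generated by conjugates of the elementary matrices $1+xE_{01}$, $x\in\Q$. So the submodule contains a class $c$ that is moved by one of these matrices. Say $c$ is fixed by $\Gamma(N_0)$. Choose a positive integer $L$ such that $k:=Lx/N_0$ is an integer divisible by $(m-1)!$. Put
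$$N=N_0L,\qquad h=\mathrm{diag}(L,L^{-1},1,\dots,1).$$

The map $1+NX\mapsto X_{01}\bmod L$ is a homomorphism from $\Gamma(N)$ onto $\Z/L$. Comparing entries shows that its kernel lies in $h\Gamma(N_0)h^{-1}$, so the kernel fixes $hc$. Hence $hc=\sum_{\zeta^L=1}c_\zeta$, where $1+NX$ multiplies $c_\zeta$ by $\zeta^{X_{01}}$. Each $c_\zeta$ is a combination of translates of $hc$, so it lies in the submodule.

The element $h(1+xE_{01})h^{-1}=1+NkE_{01}$ moves $hc$. So there is a $\zeta$ with $c_\zeta\neq0$ and $\zeta^k\neq1$. Its order divides $N$ and is at least $m$.

Finally, $\eta$ is a primitive functional and $v$ is a primitive vector in its kernel. Since $m\geq3$, there is $g\in\SL_m\Z$ with $ge_1=v$ and $\eta(gx)=x_0$. Then $gc_\zeta$ is the required eigenvector.
\end{proof}

\section{Frames}
We now describe the homology of $\Gamma=\Gamma(N)$ twisted by a test character $\psi$. A \emph{frame} is an integer $m\times m$ matrix $B\equiv1\pmod n$. Its determinant is $1$ modulo $n$, so its columns are a basis of $\Q^m$. The adjugate $\adj B$ is also the identity modulo $n$. Hence, if $X$ is an integer matrix and $1+NBX\adj B$ has determinant one, then
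\begin{equation}\label{conj}
\psi(1+NBX\adj B)=\zeta^{\eta(Xv)}.
\end{equation}

\subsection*{The complex of frames}
Let $V_j$ be the set of integer vectors congruent to $e_j$ modulo $n$, and let $K$ be the join $V_0*\dots*V_{m-1}$. It is an $(m-2)$-connected complex of dimension $m-1$. Its top simplices are the frames, and we orient them by the order of the factors. The group $\Gamma$ preserves each $V_j$ and acts freely on the frames.

\begin{lem}\label{acyclic}
If $\sigma$ is a simplex of $K$ of dimension less than $m-1$, then $H_*(\Gamma_\sigma;\C_\psi)=0$.
\end{lem}
\begin{proof}
The vertices of $\sigma$ are the columns of some frame $B$ indexed by a nonempty proper subset $S$. Let $W$ be their span. The stabilizer $\Gamma_\sigma$ fixes $W$ pointwise. Its elements that also act trivially on $\Q^m/W$ form an abelian normal subgroup $U$.

Take $j\in S$ and $k\notin S$. The element $\gamma=1+NBE_{jk}\adj B$ lies in $U$. By (\ref{conj}), $\psi(\gamma)$ is $\zeta$ or $\zeta^{1-m}$, and neither is $1$ because $n\geq m$. Since $\gamma$ is central in $U$, it acts on $H_*(U;\C_\psi)$ both trivially and by the scalar $\psi(\gamma)$. So this homology vanishes. The Hochschild--Serre spectral sequence finishes the proof.
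\end{proof}

\subsection*{The class of a frame}
Consider the equivariant homology
$$H_*^\Gamma(K;\C_\psi)=H_*(\Gamma;C_*(K)\otimes\C_\psi).$$
By Lemma \ref{acyclic}, only the frames contribute to the spectral sequence of the skeleton filtration. So this homology vanishes outside degree $m-1$, and the edge map is an isomorphism
\begin{equation}\label{edge}
H^\Gamma_{m-1}(K;\C_\psi)\cong(C_{m-1}(K)\otimes\C_\psi)_\Gamma.
\end{equation}
Since $K$ is $(m-2)$-connected, $H_i^\Gamma(K;\C_\psi)\ra H_i(\Gamma;\C_\psi)$ is onto for $i\leq m-1$. Let $\langle B\rangle\in H_{m-1}(\Gamma;\C_\psi)$ be the image of $B\otimes1$. We have proved the following.

\begin{prp}\label{frames}
The group $H_i(\Gamma;\C_\psi)$ vanishes for $i<m-1$. For $i=m-1$ it is spanned by the classes $\langle B\rangle$, and $\langle\gamma B\rangle=\psi(\gamma)^{-1}\langle B\rangle$ for $\gamma\in\Gamma$.
\end{prp}

These classes also compute the classes of tori. Suppose $A\cong\Z^{m-1}$ acts freely and simplicially on a triangulated $E\cong\R^{m-1}$. Let $\iota:A\ra\ker\psi$ be a homomorphism and $f:E\ra K$ an $\iota$-equivariant simplicial map. Then the map $H_{m-1}(A;\C)\ra H_{m-1}(\Gamma;\C_\psi)$ factors through $H^\Gamma_{m-1}(K;\C_\psi)$. If $\sum\pm\Delta$ is a fundamental cycle of $E/A$, the naturality of (\ref{edge}) gives
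\begin{equation}\label{torus}
\iota_*[A]=\sum\pm\langle f(\Delta)\rangle.
\end{equation}

\section{Proof of Theorem \ref{span}}
The goal of this section is to find a flat torus for each frame.

\begin{prp}\label{flat}
For every frame $B$, some flat cycle of $\ker\psi$ maps to a nonzero multiple of $\langle B\rangle$.
\end{prp}

Together with Proposition \ref{frames}, this shows that test characters are good. Lemma \ref{test} then gives ($\star$), and Theorem \ref{span} follows from Proposition \ref{reduction}. We prove Proposition \ref{flat} in four steps.

\subsection*{Step 1: The field}
Put $M=N\det B$ and $a_i=iM$ for $1\leq i\leq m$. Define an integer matrix $\theta$ by
$$\theta e_{j-1}=a_je_{j-1}+e_j\qquad(1\leq j\leq m),$$
and let $u_i=\theta-a_i$. Then $u_je_{j-1}=e_j$, so $u_1\cdots u_m$ fixes $e_0$. As $e_0$ is a cyclic vector for $\theta$, we get $u_1\cdots u_m=1$. Thus the $u_i$ are commuting elements of $\GL_m\Z$, and the characteristic polynomial of $\theta$ is
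$$P(x)=(x-a_1)\cdots(x-a_m)-1.$$

This polynomial is irreducible, by an argument of Schur. If $P=P_1P_2$ with monic nonconstant integer factors, then $P_1(a_i)P_2(a_i)=-1$. So $P_1+P_2$ vanishes at $m$ points, although it is nonzero of degree less than $m$.

The roots of $P$ are real. Indeed $|M|\geq3$, so $P$ alternates in sign at the $m+1$ points $(i+\frac12)M$, $0\leq i\leq m$.

\subsection*{Step 2: The units}
Let $\varepsilon_1,\dots,\varepsilon_m$ be the standard generators of $\Lambda=\Z^m/\Z(1,\dots,1)$. For $k\in\Lambda$, the matrix $u^k=u_1^{k_1}\cdots u_m^{k_m}$ is well defined. Call $\sum k_i\bmod m$ the \emph{type} of $k$. The elements of type $0$ form a subgroup $A\cong\Z^{m-1}$, generated by the differences $\varepsilon_i-\varepsilon_j$. For $k\in A$ put $\iota(k)=Bu^kB^{-1}$.

All the $u_i$ have determinant $(-1)^{m+1}$, and $u_iu_j^{-1}=1+(j-i)Mu_j^{-1}$. Therefore
$$\iota(\varepsilon_i-\varepsilon_j)=1+N(j-i)Bu_j^{-1}\adj B\in\Gamma.$$
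Modulo $M$, each $u_j$ is the cyclic shift of the basis, which fixes $v$. Since $\eta(v)=0$, formula (\ref{conj}) shows that $\iota(A)\subset\ker\psi$.

The element $\tau=\iota(\varepsilon_1-\varepsilon_2)$ generates the totally real field $B\Q[\theta]B^{-1}$, and $\iota(A)$ centralizes it. The centralizer of $\tau$ in $\SL_m\R$ acts on a maximal flat by translations, with finite kernel. If $\iota_*[A]\neq0$, then the discrete group $\iota(A)$ has rank $m-1$, and $\iota_*[A]$ is a flat cycle.

\subsection*{Step 3: The simplices}
Give $E=\Lambda\otimes\R$ its standard triangulation. The vertex set is $\Lambda$, and the top simplices are the translates of
$$\Delta_\sigma=(0,\ \varepsilon_{\sigma(1)},\ \varepsilon_{\sigma(1)}+\varepsilon_{\sigma(2)},\ \dots,\ \varepsilon_{\sigma(1)}+\dots+\varepsilon_{\sigma(m-1)}),\qquad\sigma\in S_m.$$
Each top simplex has exactly one vertex of each type. So the $\Delta_\sigma$ represent the $A$-orbits of top simplices, and $\sum\sgn(\sigma)\Delta_\sigma$ is a fundamental cycle of $E/A$.

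If $k$ has type $j$, then $Bu^ke_0\equiv e_j\pmod n$. Hence $f(k)=Bu^ke_0$ defines an $\iota$-equivariant simplicial map $E\ra K$. It sends $\Delta_\sigma$ to the frame $Bg_\sigma$, where
$$g_\sigma e_j=u_{\sigma(1)}\cdots u_{\sigma(j)}e_0\qquad(0\leq j\leq m-1).$$

\subsection*{Step 4: The determinant}
Let $p_j(x)=(x-a_1)\cdots(x-a_j)$, so that $e_j=p_j(\theta)e_0$. Expand $\prod_{i\leq j}(x-a_{\sigma(i)})$ in terms of $p_0,\dots,p_j$. The substitution $x=My$ shows that the coefficient of $p_l$ is an integer multiple of $M^{j-l}$. The coefficient of $p_j$ is $1$, and that of $p_{j-1}$ is $Mb_j$, where $b_j=\sum_{i\leq j}(i-\sigma(i))$. So $g_\sigma$ is upper unitriangular, and
$$g_\sigma=1+MX_\sigma,\qquad X_\sigma\equiv\sum_{j=1}^{m-1}b_jE_{j-1,j}\pmod M.$$
It follows that $Bg_\sigma=\gamma_\sigma B$, where $\gamma_\sigma=1+NBX_\sigma\adj B\in\Gamma$. By (\ref{conj}),
$$\psi(\gamma_\sigma)=\zeta^{b_1+\dots+b_{m-1}}=\zeta^{\sum_i(m-i)(i-\sigma(i))}.$$
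Now (\ref{torus}) and Proposition \ref{frames} give
\begin{align*}
\iota_*[A]&=\zeta^{-\sum_ii(m-i)}\sum_{\sigma\in S_m}\sgn(\sigma)\prod_{i=1}^m\zeta^{\sigma(i)(m-i)}\,\langle B\rangle\\
&=\zeta^{-\sum_ii(m-i)}\prod_{1\leq i<j\leq m}(\zeta^i-\zeta^j)\,\langle B\rangle.
\end{align*}
The product is nonzero because $n\geq m$. If $\langle B\rangle\neq0$, then $\iota_*[A]$ is a flat cycle by Step 2. If $\langle B\rangle=0$, then $\iota_*[A]$ maps to zero, and it is in any case a multiple of the flat cycle of $\tau$; in this case there is nothing to span. This completes the proof of Theorem \ref{span}.\qed

\section{Proof of Theorem \ref{growth}}
By Theorem \ref{span}, $\dim F(\Gamma(N))=b_{m-1}(\Gamma(N))-c_m$. In this section we estimate the Betti number. Let $K(N)<\GL_m(\widehat\Z)$ be the principal congruence subgroup. The space
$$Y_N=\GL_m\Q\backslash\GL_m\A/\R_{>0}\SO(m)K(N)$$
consists of $\varphi(N)$ copies of $\Gamma(N)\backslash H$.

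\subsection*{Franke's filtration}
Let $\cA$ be the space of automorphic forms on $\R_{>0}\GL_m\Q\backslash\GL_m\A$ whose generalized infinitesimal character is that of the trivial representation. For a $(\mathfrak{sl}_m,\SO(m))$-module $V$, write $H^*(V)$ for its relative Lie algebra cohomology. A \emph{datum} consists of
\begin{itemize}
\item an ordered partition $m=m_1+\dots+m_s$,
\item representations $\pi_a$ in the discrete spectrum of $\R_{>0}\GL_{m_a}\Q\backslash\GL_{m_a}\A$, and
\item real numbers $\lambda_1\geq\dots\geq\lambda_s$ with $\sum m_a\lambda_a=0$.
\end{itemize}
We require that the infinitesimal characters $J_a$ of the representations $\pi_a|\det|^{\lambda_a}$, viewed as sets of $m_a$ numbers, partition $\{\frac{m-1}2,\frac{m-3}2,\dots,\frac{1-m}2\}$. Let $I=I_\infty\otimes I_f$ be the normalized parabolic induction of these representations, and put
$$\ell=\#\{(x,y)\in J_a\times J_b\mid a<b,\ x>y\}.$$
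We use the following results of Franke \cite[Theorems 14 and 18, Section 7.4]{Fr}; for the last one see also \cite[III.3.3]{BW}.
\begin{enumerate}
\item $H^*(Y_N;\C)=H^*(\cA)^{K(N)}$.
\item The module $\cA$ has a finite filtration whose associated graded module is the sum of the modules $I\otimes\mathrm{Sym}(\C^{s-1})$, one for each datum up to reordering the blocks.\footnote{In general one must take a quotient by the permutations that fix the datum. Here there are none, since the sets $J_a$ are disjoint.} The data with $\lambda=0$ make up the smallest step $\cA_0$.
\item The degree $i$ cohomology of this module is
$$I_f\otimes H^{i-\ell}\Big(\bigoplus\mathfrak{sl}_{m_a},\ \mathrm S\big(\textstyle\prod\mathrm O(m_a)\big);\ \bigotimes\pi_{a,\infty}\otimes E\Big),$$
where $E$ is irreducible, finite dimensional, and has infinitesimal character dual to that of $\bigotimes\pi_{a,\infty}$.
\end{enumerate}

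\begin{lem}\label{data}
Suppose a datum has cohomology in degree $i\leq m-1$. Then either $s=1$ and $\pi_1$ is a character, or $i=m-1$ and one of the following holds.
\begin{itemize}
\item[(a)] The blocks have sizes $1$ and $m-1$, both $\pi_a$ are characters, and $\lambda\neq0$.
\item[(b)] Up to order, the blocks are $(2,m-2)$, $\pi_1$ comes from a holomorphic cusp form of weight $m$, $\pi_2$ is a character, and $\lambda=0$.
\item[(c)] $s=1$, and either $m=3$ and $\pi_1$ is cuspidal, or $m=4$ and $\pi_1$ is the residual representation attached to a holomorphic cusp form of weight $3$.
\end{itemize}
\end{lem}
\begin{proof}
Since $\pi_a$ is unitary, $J_a$ is symmetric about $\lambda_a$. Let $a<b$ and reflect both entries of a pair $(x,y)\in J_a\times J_b$ in these centers. The two values of $x-y$ are nonzero and add up to $2(\lambda_a-\lambda_b)\geq0$, so at least one is positive. Thus the blocks $a$ and $b$ contribute at least $m_am_b/2$ to $\ell$.

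If $\pi_a$ is a character, then $J_a$ is a string of consecutive numbers. If it is not, then $\pi_{a,\infty}$ is infinite dimensional, and it has no cohomology in degrees below the real rank $m_a-1$, for any $E$ \cite[V.3.4]{BW}.

Suppose $s\geq2$ and all the $\pi_a$ are characters. The strings are disjoint and occur in decreasing order, so $\ell=\sum_{a<b}m_am_b\geq m-1$. Equality gives (a).

Suppose $s\geq2$ and a block of size $k\geq2$ is not a character. Then
$$i\geq(k-1)+k(m-k)/2\geq m-1.$$
Equality forces $k=2$, $s=2$, $\ell=m-2$, and the other block to be a character. The complement of its string consists of the two largest numbers, the two smallest, or the two extreme ones. In the first two cases $\ell=2(m-2)$. The third case gives (b).

Finally suppose $s=1$ and $\pi_1$ is not a character. By \cite{MW}, $m=dk$ with $d\geq2$, and $\pi_1$ is the Speh representation formed from $k$ copies of a cuspidal representation of $\GL_d$. The archimedean component of the latter is unitary and generic, with regular half-integral infinitesimal character, so it is tempered. Hence $\pi_{1,\infty}$ is the cohomological representation attached to the Levi subgroup $(\GL_k\C)^{\lfloor d/2\rfloor}$, with an extra factor $\GL_k\R$ when $d$ is odd \cite{Sp}. Its lowest cohomological degree is half the codimension of the symmetric space of this subgroup in that of $\GL_m\R$ \cite{VZ}. This equals
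$$\frac{m(m+1-k)}4\geq\frac{m(m+2)}8\quad(d\text{ even}),\qquad\frac{(m+1)(m-k)}4\geq\frac{m(m+1)}6\quad(d\text{ odd}).$$
It is at most $m-1$ only for $(d,k)=(2,2)$ or $(3,1)$, and then it equals $m-1$. This gives (c).
\end{proof}

\subsection*{The count}
By Lemma \ref{data}, $H^{m-2}(\cA/\cA_0)=0$. So the sequence
$$0\ra H^{m-1}(\cA_0)\ra H^{m-1}(\cA)\ra H^{m-1}(\cA/\cA_0)$$
is exact. The characters and the data (b) and (c) make up the first term. The last term is bounded by the data (a). We take $K(N)$-invariants and divide dimensions by $\varphi(N)$.

There are $\varphi(N)$ characters of conductor dividing $N$. So the data with $s=1$ and $\pi_1$ a character contribute $c_m$.

In case (a) there are two orders for the blocks and $\varphi(N)^2$ pairs of characters. Each choice gives dimension at most $|\mathbb P^{m-1}(\Z/N)|$. The contribution is at most $2\varphi(N)|\mathbb P^{m-1}(\Z/N)|\leq2N^m$.

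In case (b) we have $\ell=m-2$. The degree one cohomology of the weight $m$ discrete series relative to $\SO(2)$ is two dimensional. The nonidentity component of $\mathrm S(\mathrm O(2)\times\mathrm O(m-2))$ exchanges its holomorphic and antiholomorphic lines. So the archimedean factor in (3) is one dimensional, for every $\pi_2$. Let $s_m(N)$ be the dimension of the space of weight $m$ cusp forms for the principal congruence subgroup of level $N$ in $\SL_2\Z$. For $m,N\geq3$,
$$s_m(N)=\Big(\frac{m-1}{24}-\frac1{4N}\Big)|\SL_2(\Z/N)|,\qquad\sum_{\pi_1}\dim\pi_{1,f}^{K(N)}=\varphi(N)s_m(N).$$
There are $\varphi(N)$ choices of $\pi_2$. Induction multiplies dimensions by the number $g_m(N)$ of free rank two summands of $(\Z/N)^m$. So case (b) contributes $g_m(N)\varphi(N)s_m(N)$. This equals $\beta_m(N)$, because
$$g_m(N)\,|\GL_2(\Z/N)|=N^{2m}\prod_{p\mid N}(1-p^{-m})(1-p^{1-m}).$$
This proves the lower bound for all $m$, and the upper bound for $m\geq5$.

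It remains to bound case (c) for $m=4$. The residual representation attached to a weight $3$ representation $\pi$ is a quotient of the one induced from $\pi|\det|^{1/2}\otimes\pi|\det|^{-1/2}$. Its archimedean cohomology has bounded dimension. So the contribution is at most a constant times
$$\frac{g_4(N)}{\varphi(N)}\sum_\pi\big(\dim\pi_f^{K(N)}\big)^2\leq g_4(N)s_3(N)\max_\pi\dim\pi_f^{K(N)}.$$
A diagonal conjugate of $K(N)<\GL_2(\widehat\Z)$ is the subgroup of $K_0(N^2)$ with diagonal entries $1$ modulo $N$. Its fixed space splits under $K_0(N^2)$ into at most $\varphi(N)$ eigenspaces, since the center acts by a fixed character. Each eigenspace lies in the $K_1(N^2)$-fixed space of a twist of $\pi$. By newform theory \cite{Ca}, its dimension is at most the number of divisors of $N^2$. The contribution is therefore $O_\epsilon(g_4(N)\varphi(N)s_3(N)N^\epsilon)=O_\epsilon(N^{8+\epsilon})$.\qed

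\subsection*{Proof of Corollary \ref{peripheral}}
A homology class is peripheral exactly when it is killed by every cohomology class that restricts to zero on the boundary.

For $m=3$, the group $\Gamma_0(53)$ has nonzero cuspidal cohomology \cite{AGG}, and hence so does $\Gamma(53)$. Cuspidal cohomology occurs in degrees $2$ and $3$ with the same dimension, and it restricts to zero on the boundary. By Theorem \ref{span} the flat cycles span $H_2$, so one of them pairs nontrivially with a cuspidal class.

For $m\geq5$, a class of degree $m-1$ that vanishes on the boundary has a compactly supported representative. It therefore has a square integrable harmonic representative. Such forms come from the discrete spectrum \cite{BG}, so by Lemma \ref{data} they are invariant forms. These vanish on flat cycles.\qed

\section{Other groups}\label{other}
In this section we prove Theorem \ref{general} by verifying ($\star$). Apartments of the Tits building take the place of frames, and the Weyl denominator takes the place of the Vandermonde determinant.

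Let $\mathbf S$ be a maximal $\Q$-split torus of $\bG$. Embed $\bG$ in some $\SL_d$ so that $\mathbf S$ is diagonal. By \cite[Th\'eor\`eme 7.2]{BT}, $\mathbf S$ is a maximal torus of a split $\Q$-subgroup $\bG_0$, whose roots are the relative roots $\alpha$ for which $2\alpha$ is not a root. For this root system let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\beta$ the highest root, $\rho$ half the sum of the positive roots, and $W$ the Weyl group. Put $\alpha_0=-\beta$ and $I=\{0,\dots,r\}$. Any $r$ of the $\alpha_i$ are independent, and all of them together satisfy a positive linear relation.

For $i\in I$, choose a rational $\mathfrak{sl}_2$-triple $(E_i,\alpha_i^\vee,F_i)$ in $\mathrm{Lie}\,\bG_0$, with $E_i$ of weight $\alpha_i$. Let $\Sigma$ be the apartment of $\mathbf S$ in the rational Tits building of $\bG$. It is an $(r-1)$-sphere.

\subsection*{Step 1: The characters}
Take a submodule of $\cH^i$ with nontrivial action. By strong approximation the action extends to $\bG(\A_f)$, and some $\bG(\Q_p)$ acts nontrivially. The group $\bG(\Q_p)$ is generated by unipotent elements and has no proper noncentral normal subgroups, apart from those coming from a direct factor \cite[\S7.2]{PlR}. So it is generated by the conjugates of the root group of $\beta$. Thus there are a class $c$ in the submodule and $Y\in\mathfrak g_\beta\otimes\Q_p$ with $\exp(Y)c\neq c$.

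Put $K_j=\bG(\Q_p)\cap(1+p^jM_d\Z_p)$ and $\mathfrak L=(\mathfrak g\otimes\Q_p)\cap M_d\Z_p$. For $j\geq2$, the logarithm is a bijection $K_j\ra p^j\mathfrak L$ and a homomorphism modulo $p^{2j-1}\mathfrak L$. Say $c$ is fixed by $K^pK_{j_0}$, where $j_0\geq2$ and $K^p$ is a compact open subgroup away from $p$. Let $\Gamma_j=G\cap K^pK_{j_0+j}$ and $h=\beta^\vee(p^j)\in\bG(\Q_p)$.

The weights of $\beta^\vee$ on $\mathfrak g$ are at most $2$, and the weight $2$ space is $\mathfrak g_\beta$. So $hc$ is fixed by every element of $K_{j_0+j}$ whose logarithm has $\mathfrak g_\beta$-component in $p^{j_0+2j}\mathfrak L$. Hence $hc$ is a sum of eigenvectors for characters of the form
$$\psi_j(\gamma)=e\big(p^{-2j}\xi_j(\log\gamma)\big).$$
Here $e$ is a character of $\Q_p$ with kernel $\Z_p$, and $\xi_j$ is a linear functional with $\xi_j(\mathfrak L)\subset p^{-j_0}\Z_p$. For large $j$ the element $\exp(p^{2j}Y)$ lies in $K_{j_0+j}$ and moves $hc$. So one of the nonzero eigenvectors has $\xi_j(Y)\notin\Z_p$. Passing to a subsequence, we may assume $\xi_j\ra\xi\neq0$.

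We will show that the character $\psi_j$ of $\Gamma_j$ is good for large $j$.

\subsection*{Step 2: Generic apartments}
Call $g\in\bG(\Q_p)$ \emph{admissible} if $\xi(\Ad(g)F_i)\neq0$ for all $i\in I$. This is a nonempty Zariski open condition, since the conjugates of $F_i$ span $\mathfrak g$.

Let $k$ be the function field of $\bG^I$, and let $g_i\in\bG(k)$ be the coordinate projections. For nonempty $S\subset I$, let $k_S$ be the field of functions on $\bG^S$ that are invariant under simultaneous left translation. Rational points are Zariski dense in $\bG$, so by specialization $\bG$ still has rank $r$ over all these fields. Write $\Delta(k_S)\subset\Delta(k)$ for the Tits buildings. The subcomplex $\Delta_S=g_i\Delta(k_S)$ does not depend on the choice of $i\in S$, and it increases with $S$. By the Solomon--Tits theorem it is $(r-2)$-connected, and its top homology is generated by apartments.

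By induction on $|S|$, choose chains $f_S\in C_{|S|-1}(\Delta_S)$ for $S\neq I$, so that $f_{\{i\}}$ is a vertex and $\partial f_S=\sum_i\pm f_{S\setminus i}$ with the usual signs. Each simplex of $f_S$ has the form $h\sigma$, with $\sigma\subset\Sigma$ and $h\in g_i\bG(k_S)$. Write the cycle $\sum_i\pm f_{I\setminus i}$ as an integer combination of apartments $h\Sigma$, with $h\in g_0\bG(k_I)$.

Altogether we have used finitely many $h$. Each is a left equivariant rational map $\bG^S\dashrightarrow\bG$, and in particular is dominant. So there is a point $(\bar g_i)\in G^I$ at which all of them are defined and take admissible values. The same then holds on a compact neighborhood $\prod_iK_{j_1}\bar g_i$. Let $\mathcal C$ be the set of all values taken there. It is compact, consists of admissible elements, and satisfies $K_{j_1}\mathcal C=\mathcal C$.

From now on $j$ is large, $\Gamma=\Gamma_j\subset K_{j_1}$, and $\psi=\psi_j$. Given $g\in G\cap\mathcal C$, replace $(E_i,F_i)$ by $(y_i^{-1}E_i,y_iF_i)$, with $y_i\in\Q^*$ chosen so that
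$$\xi_j(\Ad(g)F_i)\in\rho(\alpha_i^\vee)+p^{2j}\Z_p.$$
Since $\rho(\alpha_i^\vee)\neq0$ and $\mathcal C$ is compact, the valuations of the $y_i$ are bounded independently of $j$ and $g$. So there is a constant $C$, also independent of $j$ and $g$, with the following property. Let $M$ be $p^{j+C}$ times a sufficiently divisible integer prime to $p$. Then for all $t\in M\Z$,
\begin{equation}\label{value}
g\exp(tF_i)g^{-1}\in\Gamma,\qquad\psi\big(g\exp(tF_i)g^{-1}\big)=e\big(p^{-2j}t\rho(\alpha_i^\vee)\big).
\end{equation}

\subsection*{Step 3: Apartments span}
Let $\Delta'$ be the union of the apartments $g\Sigma$ with $g\in G\cap\mathcal C$. It is $\Gamma$-invariant. Because of the positive relation among the $\alpha_i$, the unipotent radical $U$ of the parabolic subgroup of any simplex of $\Sigma$ contains some $\exp(\Q F_i)$. By (\ref{value}) with $t=M$, the character $\psi$ is nontrivial on $\Gamma\cap gUg^{-1}$. This nilpotent group has the same complex homology as its finite index subgroups, so its $\psi$-twisted homology vanishes. As in Lemma \ref{acyclic}, the twisted homology of every simplex stabilizer in $\Delta'$ vanishes.

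Let $D_*$ be the chain complex of $\Delta'$ with the group $D_r$ of all $(r-1)$-cycles added in degree $r$. Then $H_a(\Gamma;D_*\otimes\C_\psi)$ is zero for $a<r$, and equals $(D_r\otimes\C_\psi)_\Gamma$ for $a=r$. The augmentation thus assigns a class $\langle z\rangle\in H_r(\Gamma;\C_\psi)$ to each $z\in D_r$, and $\langle\gamma z\rangle=\psi(\gamma)^{-1}\langle z\rangle$.

We use the following analogue of (\ref{torus}). Let a group mapping to $\Gamma$ act freely on an $r$-dimensional complex $E$. Let $f$ be an equivariant, augmentation preserving chain map from the $(r-1)$-skeleton of $E$ to $\Delta'$. Then $f$ extends to $D_*$ by $\sigma\mapsto f(\partial\sigma)$. So twisted cycles of the quotient of dimension less than $r$ map to zero in $H_*(\Gamma;\C_\psi)$, and an $r$-cycle $\sum z_\sigma\sigma$ maps to $\sum z_\sigma\langle f(\partial\sigma)\rangle$.

Apply this to the join $E=\Gamma\bar g_0*\dots*\Gamma\bar g_r$, with $f$ obtained by evaluating the chains $f_S$. The join is free and $(r-1)$-connected, so its quotient carries all the twisted homology of $\Gamma$ in degrees at most $r$. We conclude that $H_a(\Gamma;\C_\psi)=0$ for $a<r$, and that $H_r(\Gamma;\C_\psi)$ is spanned by the classes $\langle g\Sigma\rangle$ with $g\in G\cap\mathcal C$.

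\subsection*{Step 4: The units}
Fix such a $g$, with the $F_i$ normalized as in Step 2. The affine Weyl group $\widetilde W=\langle s_i\mid i\in I\rangle$ acts on $\mathrm{Lie}\,\mathbf S$ through its linear part, by $s_ia=a-\alpha_i(a)\alpha_i^\vee$. Put
$$\theta(a)=a+\sum_{i\in I}E_i,\qquad x_{s_i}(a)=\exp(\alpha_i(a)F_i).$$
Since $[F_i,E_l]=0$ for $l\neq i$, a calculation in $\mathfrak{sl}_2$ gives $\Ad(x_{s_i}(a))\theta(a)=\theta(s_ia)$. We claim that the rule
$$x_{ww'}(a)=x_w(w'a)\,x_{w'}(a)$$
defines $x_w(a)$ consistently for all $w\in\widetilde W$. The relation $s_i^2=1$ is immediate. The product along a relator $(s_is_l)^{m_{il}}$ centralizes $\theta(a)$. It is unipotent, because $\alpha_i$ and $\alpha_l$ are independent. For generic $a$, the element $\theta(a)$ is regular semisimple in $\mathrm{Lie}\,\bG_0$, so the product is $1$. Being polynomial in $a$, it is $1$ for all $a$.

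Now take $a=M\delta$, where $\delta$ is the sum of the positive coroots. Choose $M$ as in (\ref{value}), and so large that $\theta(a)$ is regular semisimple. By (\ref{value}), all the elements $gx_w(a)g^{-1}$ lie in $\Gamma$. Since $\alpha_i(b)\rho(\alpha_i^\vee)=\rho(b-s_ib)$, the values of $\psi$ telescope to give
\begin{equation}\label{telescope}
\psi(gx_w(a)g^{-1})=e\big(p^{-2j}\rho(a-wa)\big).
\end{equation}
Let $A\cong\Z^r$ be the translation subgroup of $\widetilde W$, and put $y(w)=x_{w^{-1}}(a)^{-1}$. Then
$$y(ws_i)\in y(w)\exp(\Q F_i),\qquad y(tw)=y(t)y(w)\quad(t\in A).$$
By (\ref{telescope}), $\iota(t)=gy(t)g^{-1}$ is a homomorphism $A\ra\ker\psi$. The elements $y(t)$ centralize $\theta(a)$, so $\iota(A)$ lies in a $\Q$-torus of dimension $r$. If $\iota_*[A]\neq0$, then $\iota(A)$ is a discrete subgroup of rank $r$. In that case the torus is $\R$-split, and $\iota_*[A]$ is a flat cycle.

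\subsection*{Step 5: The Weyl denominator}
Let $E\cong\R^r$ be the Coxeter complex of $\widetilde W$, with fundamental alcove $T$. For a nonempty proper subset $J\subset I$, let $T_J$ be the face fixed by the $s_i$, $i\in J$. Let $\Sigma_J$ be the intersection of the hemispheres $\{\alpha_i\leq0\}$, $i\in J$, in $\Sigma$. It is a contractible subcomplex, and it is fixed pointwise by $\exp(\Q F_i)$ for $i\in J$.

By the acyclic carrier lemma, there is an augmentation preserving chain map $\phi$ from $\partial T$ to $\Sigma$ that sends each $T_J$ into $\Sigma_J$. The $r+1$ hemispheres cover $\Sigma$ and have no common point, so this cover has the same nerve as the cover of $\partial T$ by its facets. Hence $\phi$ is an isomorphism on homology, and $\phi(\partial T)=\pm\Sigma$.

The formula $f(wT_J)=gy(w)\phi(T_J)$ gives a well defined $\iota$-equivariant chain map from the $(r-1)$-skeleton of $E$ to $\Delta'$. The chain $\sum_{w\in W}\sgn(w)wT$ is a fundamental cycle of $E/A$. By Step 3, (\ref{telescope}) and the Weyl denominator formula,
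\begin{align*}
\iota_*[A]&=\pm\sum_{w\in W}\sgn(w)\,e\big(p^{-2j}(\rho-w\rho)(a)\big)\,\langle g\Sigma\rangle\\
&=\pm\prod_{\alpha>0}\big(1-e(p^{-2j}\alpha(a))\big)\,\langle g\Sigma\rangle.
\end{align*}
Each $\alpha(a)=M\alpha(\delta)$ has $p$-adic valuation $j+O(1)$, which is less than $2j$. So the product is nonzero, and every nonzero class $\langle g\Sigma\rangle$ is a multiple of a flat cycle. Thus $\psi$ is good. This proves ($\star$) and Theorem \ref{general}.\qed

\section{Questions}
The results above leave the following points open.
\begin{itemize}
\item (Growth for $m=3$ and $m=4$) For $m=3$ we have $F(\Gamma(N))=H_2(\Gamma(N);\Q)$. Is its dimension $O(N^6)$? By Lemma \ref{data}, this is equivalent to the same bound for cuspidal cohomology. For $m=4$, is the dimension asymptotic to $\beta_4(N)$?
\item (Smaller $\Q$-rank) Does Theorem \ref{general} hold when the $\Q$-rank is less than the real rank? Our proof uses rational unipotent elements, so it says nothing about uniform lattices.
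\item (Integral homology) Flat tori generate a subgroup of finite index in the kernel of $H_{m-1}(\Gamma;\Z)\ra H_{m-1}(\SL_m\Q;\Q)$. How does this index grow with the level?
\end{itemize}

\end{document}
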